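\documentclass{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\db}{\partial_{\bar h}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thm}{Theorem}

\title{Crossing Elliptic Curves and the Oka Property for Sextic Fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that almost every smooth sextic hypersurface in $\bP^5$ is an Oka manifold. Such a Calabi--Yau fourfold is therefore a holomorphic image of $\bC^4$, and its Kobayashi--Eisenman volume form vanishes identically, as predicted by Kobayashi. We use neither a fibration nor a moving family of elliptic curves. The entire maps come from two rigid elliptic curves meeting at a point, where their flat structures generate an Engel distribution.
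\end{abstract}

\section{Introduction}

A general complete intersection of large multidegree is hyperbolic, and its cotangent bundle is ample once the codimension reaches the dimension. D.~Brotbek obtained cases of both statements in \cite{Bro14}, and they were settled in \cite{Bro17,BD18,Xie18}; see \cite{GHX26} for recent work on the degree. The opposite behaviour is expected as soon as the canonical bundle is trivial. Kobayashi predicted that the intrinsic pseudometric and pseudovolume form of a Calabi--Yau manifold degenerate (see \cite{Voi03}). A much stronger property is to be an \emph{Oka manifold}: every holomorphic map from a neighbourhood of a compact convex set $K\subset\bC^m$ to $X$ is a uniform limit on $K$ of entire maps $\bC^m\to X$ \cite{For17}.

The pseudovolume form of a projective K3 surface vanishes because the surface is covered by elliptic curves \cite{GG80,MM83}. Recently S.-Y.~Xie and S.~Zhao proved that Oka K3 surfaces are dense \cite{XZ26}, and a proof for all K3 surfaces is given in \cite{OAI26}. In higher dimension, the Oka Calabi--Yau manifolds of \cite{XZ26,ADGWXb} are fibred in elliptic curves or abelian varieties. This approach is not available for hypersurfaces. C.~Voisin showed that a very general Calabi--Yau hypersurface is not swept out by abelian varieties of dimension at least two \cite{Voi04}, and in dimension at least three it is not expected to be swept out by elliptic curves either \cite{Voi03}.

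Here we treat Calabi--Yau hypersurfaces of dimension four.

\begin{theorem}\label{main}
The space of smooth sextics $X\subset\bP^5$ has a dense subset, open in the classical topology and with complement of measure zero, whose members have the following properties.
\begin{enumerate}
\item $X$ is an Oka manifold.
\item There is a surjective holomorphic map $\bC^4\to X$, and $X$ contains an entire curve which is dense in the classical topology.
\item The Kobayashi--Eisenman pseudovolume form and the Kobayashi--Royden pseudometric of $X$ vanish identically.
\end{enumerate}
\end{theorem}

A general sextic fourfold contains finitely many plane cubics, and each of them meets the residual cubic in its plane at nine points. We thicken the universal cover of each cubic to a tube whose radius decays like $|h|^{-1/3}$. We then smooth one crossing into holomorphic cylinders $\bC^*\to X$ with one end in each tube. The exponent $1/3$ leaves exactly enough freedom for these cylinders to fill an open set.

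The result has two limits. The sextics we discard are defined by real analytic conditions, and we do not prove that they lie in a proper algebraic subset. The method also needs two elliptic curves that meet, so it does not reach general Calabi--Yau hypersurfaces of higher dimension.

The argument has three parts. Section \ref{flex} reduces the Oka property to a local property of points, which passes from the boundary of a disc to its centre. Section \ref{cyl} constructs the cylinders and establishes this property along two crossing elliptic curves. Section \ref{sextic} applies this to sextics.

\section{Flexible Points and the Oka Property}\label{flex}

This section builds on F.~Forstneri\v{c}'s gluing method \cite{For17} and on Y.~Kusakabe's use of entire curves in mapping spaces \cite{Kus21}. That a local approximation property implies the Oka property was shown by An, Du, Guo, Wang and Xie \cite{ADGWXa}; see also \cite{OAI26}. We claim no priority for this principle, but we prove the version that we need.

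Let $X$ be a connected complex manifold of dimension $n$ with a complete Riemannian distance. We write $\Delta_R$ for the disc of radius $R$, and $\bB$ for a ball centred at $0\in\bC^n$, which we shrink freely. A \emph{thickening} over an open set $O\subset\bC^k$ is a holomorphic map $F:O\times\bB\to X$ such that every $F(x,\cdot)$ is injective. A map $g$ which is holomorphic near a compact convex set equals $F(\cdot,0)$ near that set for some thickening $F$, because its graph has a Stein neighbourhood and $g^*TX$ is trivial.

\subsection{Switching and gluing}

Let $D_0,D_1\subset\bC$ be the closed discs of radius $1/3$ centred at $0$ and $1$.

\begin{definition}
Let $P\subset\bC^k$ be open and $f_0,f_1:P\to X$ holomorphic. We write $f_0\sim f_1$ if for every compact $P'\subset P$, every $R>2$ and every $\epsilon>0$, there is a map $H$ to $X$, holomorphic near $P'\times\overline\Delta_R$, such that $H(x,\lambda)$ is $\epsilon$-close to $f_i(x)$ for $x\in P'$, $\lambda\in D_i$, $i=0,1$.
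\end{definition}

This relation is symmetric and is preserved by holomorphic precomposition.

\begin{remark}\label{runge}
By Runge's theorem there are polynomials $\chi$ arbitrarily close to $0$ on $D_0$ and to $1$ on $D_1$. Hence $H(\cdot,0)\sim H(\cdot,1)$ for every holomorphic $H:P\times\bC\to X$. Likewise, if $F:O\to X$ is a locally uniform limit of entire maps $\tilde F$, then $F\circ\varphi_0\sim F\circ\varphi_1$ for all holomorphic $\varphi_0,\varphi_1:P\to O$. Indeed one can use $\tilde F(\varphi_0+\chi(\lambda)(\varphi_1-\varphi_0))$.
\end{remark}

We denote by $\zeta$ the first coordinate of $\bC^m$. For $S\subset\bC^m$ and $A\subset\bC$ we put $S_A=S\cap\{\zeta\in A\}$.

\begin{lemma}\label{glue}
Let $\Omega\subset\bC^m$ be a smooth bounded strongly convex domain, $P\subset\bC^k$ a bounded open set, and $\bC=A\cup B$ an open cover. Let $G$ be a thickening defined near the closure of $\Omega_{A\cap B}\times P\times\bB$. Fix $\bB'\Subset\bB$ and $\delta>0$. Suppose that holomorphic maps $F_A:\Omega_A\times P\times\bB\to X$ and $F_B:\Omega_B\times P\times\bB\to X$ are both close enough to $G$ on the overlap. Then there are holomorphic maps $a$ and $b$, from $\Omega_A\times P\times\bB'$ and $\Omega_B\times P\times\bB'$ to $\bC^n$, bounded by $\delta$, such that $F_A(x,\tau+a)=F_B(x,\tau+b)$ on the overlap.
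\end{lemma}

\begin{proof}
For $\tau$ in an intermediate ball we have $F_A(x,\tau)=F_B(x,\tau+c(x,\tau))$, where $c$ is holomorphic and both $c$ and $\partial_\tau c$ are as small as we wish. Use a cut-off function of $\zeta$ and an integral solution operator for $\bar\partial$ on $\Omega$ which is bounded in the supremum norm \cite{HL84}. They split every bounded holomorphic $\varphi$ on the overlap as $S_B\varphi-S_A\varphi$, with $S_A$, $S_B$ bounded linear operators. The map $\varphi\mapsto c(x,\tau+S_A\varphi)$ is a contraction of a small ball. If $\varphi$ is its fixed point, take $a=S_A\varphi$ and $b=S_B\varphi$.
\end{proof}

\begin{lemma}\label{trans}
If $f_0\sim f_1\sim f_2$ on $P\times\bB$ and $f_1$ is a thickening, then $f_0\sim f_2$.
\end{lemma}

\begin{proof}
Work on $\Omega=\Delta_{R+1}$. Choose a polynomial $\chi$ sending the parts $\re\lambda\le1/3$ and $\re\lambda\ge2/5$ of $\overline\Omega$ into $D_0$ and $D_1$ respectively. Choose $\chi'$ doing the same for $\re\lambda\le3/5$ and $\re\lambda\ge2/3$. Let $H$, $H'$ be given by the two relations. Then $H(\cdot,\chi(\lambda))$ on $\re\lambda<3/5$ and $H'(\cdot,\chi'(\lambda))$ on $\re\lambda>2/5$ are both arbitrarily close to $f_1$ on the overlap. Glue them by Lemma \ref{glue}.
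\end{proof}

A \emph{comb} is either a closed disc together with at least three equally spaced radial rays, or a closed half-plane together with finitely many rays perpendicular to its boundary. Its \emph{cells} are the components of its complement.

\begin{lemma}\label{patch}
Let $K\subset\bC^m$ be compact and convex, $\Lambda$ a comb, and $G$ a thickening over a neighbourhood of $K_\Lambda$. Suppose that for each cell $V$ there is a thickening $G_V$ over a neighbourhood of $K_{\overline V}$ such that $G\sim G_V$ over a neighbourhood of $K_{\partial V}$. Then $G(\cdot,0)$ is a uniform limit on $K_\Lambda$ of maps holomorphic near $K$.
\end{lemma}

\begin{proof}
Let $\rho$ be the distance from $\zeta$ to $\Lambda$. Take a strongly convex neighbourhood $\Omega$ of $K$ and $\delta>0$, both small. Then $G$ is defined near $\overline\Omega\cap\{\rho\le5\delta\}$, each $G_V$ is defined near $\overline\Omega_{\overline V}$, and $G\sim G_V$ near the intersection of these two sets.

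Every component of $\{2\delta<\rho<3\delta\}\subset\bC$ is unbounded. So Runge's theorem gives a polynomial $\chi(\zeta)$ sending $\overline\Omega\cap\{\rho\le2\delta\}$ into $D_0$ and $\overline\Omega\cap\{\rho\ge3\delta\}$ into $D_1$. Put $A=\{\rho<2\delta\}\cup\{\rho>3\delta\}$ and $B=\{\delta<\rho<4\delta\}$. Let $F_A$ be $G$ where $\rho<2\delta$, and $G_V$ on the part of $V$ where $\rho>3\delta$. On $B\cap V$ let $F_B=H_V(\cdot,\chi(\zeta))$, with $H_V$ given by the relation $G\sim G_V$. On the overlap $F_B$ is as close to $F_A$ as we wish, and Lemma \ref{glue} applies.
\end{proof}

\subsection{Propagation across discs}

\begin{definition}
Let $K\subset\bC^m$ be compact and convex, with $m\ge0$. A map $g$ holomorphic near $K$ is \emph{flexible} if there are a neighbourhood $W$ of $K$ and $\eta>0$ with the following property: any two holomorphic maps $f_0(w,x)$, $f_1(w,x)$ on an open subset of some $W\times\bC^k$, which stay within distance $\eta$ of $g(w)$, satisfy $f_0\sim f_1$. When $m=0$ we speak of a \emph{flexible point}.
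\end{definition}

Flexibility is an open condition. To verify it, it is enough to find one thickening $F$ of $g$ such that $F(w,t)\sim F(w,t')$ as maps of $(w,t,t')$. Indeed, maps close to $g(w)$ can be written $F(w,t(w,x))$.

\begin{proposition}\label{disc}
Let $g$ be holomorphic near $\overline\Delta_1\times K$, and suppose that $g(\zeta,\cdot)$ is flexible whenever $|\zeta|=1$. Then $g$ is flexible. Moreover, for every $R$, it is a uniform limit on $\overline\Delta_1\times K$ of maps holomorphic near $\overline\Delta_R\times K$.

In particular, the centre of a holomorphic disc is flexible if all its boundary points are.
\end{proposition}

\begin{proof}
Let $F$ be a thickening of $g$. By compactness there are $r>1$ and one pair $(W,\eta)$ which works for all $g(\zeta,\cdot)$ with $|\zeta|=r$. We may assume that $F$ is defined over a neighbourhood of the compact set $\overline\Delta_r\times\overline W$. Let $K_1\subset W$ be a compact convex neighbourhood of $K$. Let $\Lambda$ be a comb based on $\overline\Delta_r$, with so many rays that $g(\cdot,w)$ varies by less than $\eta/3$ on each arc between consecutive rays. Choose a ball $\bB_1$ so small that
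$$G_0(\zeta,w,t,t')=F(\zeta,w,t+\zeta t')$$
is within $\eta/3$ of $g(\zeta,w)$ for $t,t'\in2\bB_1$.

Fix $R>r$. By Mergelyan's theorem, choose a polynomial $\psi$ which is close on $\Lambda\cap\overline\Delta_R$ to the radial retraction onto $\overline\Delta_r$. For each cell $V$ pick $\zeta_V\in\partial V$ with $|\zeta_V|=r$, and put
$$G=G_0(\psi(\zeta),w,t+\tau,t'),\qquad G_V=F(\zeta_V,w,\tau).$$
Near $\partial V\cap\overline\Delta_R$ both maps are within $\eta$ of $g(\zeta_V,w)$, so $G\sim G_V$ there. By Lemma \ref{patch}, $G_0$ is a uniform limit on $\overline\Delta_r\times K_1\times\overline\bB_1^2$ of maps holomorphic near $\overline\Delta_R\times K_1\times\overline\bB_1^2$. This proves the approximation statement.

Substitute $\zeta=\zeta_0+\chi(\lambda)(\zeta_1-\zeta_0)$ in these approximations, with $\chi$ as in Remark \ref{runge}. Since $R$ is arbitrary, we get
$$G_0(\zeta_0,w,t,t')\sim G_0(\zeta_1,w,t,t')$$
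as maps of all five variables, with $\zeta_0,\zeta_1\in\Delta_r$. Fix $1<r_1<\zeta_*<r$. For $|\zeta|<r_1$ and small $s,s''\in\bC^n$, the affine function with values $s$ at $\zeta$ and $s''$ at $\zeta_*$ has its coefficients in $\bB_1$. Hence
$$F(\zeta,w,s)\sim F(\zeta_*,w,s'')\sim F(\zeta,w,s').$$
The middle map is a thickening in $s''$, so Lemma \ref{trans} shows that $g$ is flexible.
\end{proof}

\begin{theorem}\label{oka}
If every point of $X$ is flexible, then $X$ is an Oka manifold.
\end{theorem}

\begin{proof}
We prove by induction on $m$ that every map $f$ holomorphic near $K\times M$ is a uniform limit there of entire maps. Here $K\subset\bC^m$ is compact and convex, and $M$ is a closed polydisc of any dimension.

Let $m=0$. By Proposition \ref{disc} and induction on $\dim M$, all maps from closed polydiscs are flexible. The same proposition then lets us enlarge the radii one at a time, and we pass to the limit.

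Let $m>0$. We may assume that $K$ is a polytope, obtained from a large cube by finitely many cuts. By the case $m=0$ it is enough to undo one cut. So let $K=K'\cap\{\re\zeta\le0\}\ne K'$ in suitable affine coordinates. We must approximate $f$ by maps holomorphic near $K'\times M$.

Let $F$ be a thickening of $f$, and put $S=(K\times M)\cap\{\re\zeta=0\}$. Each slice $S\cap\{\im\zeta=c\}$ has small neighbourhoods which are products of a convex set in $\bC^{m-1}$ and a polydisc. By induction, it has a convex neighbourhood $N$ such that $F$ is a locally uniform limit of entire maps on $N\times\bB$. Subdivide the interval $\im\zeta(S)$ by points $c_j$, endpoints included, so that each resulting closed piece of $S$ lies in one such $N$. Let $\Lambda$ be the union of $\{\re\zeta\le0\}$ and the rays $\im\zeta=c_j$. Each cell $V$ then has an associated set $N_V\supset S_{\partial V}$.

Pick $a_j\in S$ with $\im\zeta(a_j)=c_j$. Define $\theta_j$ on $\Lambda$ to be $\min(\re\zeta/\delta,1)$ on the $j$-th ray and $0$ elsewhere. The map
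$$x\mapsto x+\sum_j\theta_j(\zeta)(a_j-x)$$
is the identity on $K\times M$. For small $\delta$ it sends $(K'\times M)_{\partial V}$ into $N_V$. Approximating the $\theta_j$ by Mergelyan's theorem gives a polynomial map $\psi$ with the latter property, close to the identity on $K\times M$. Put $G=F(\psi(x),\tau)$ and $G_V=F(a_j,\tau)$, where the $j$-th ray is adjacent to $V$. By Remark \ref{runge}, $G\sim G_V$ near $(K'\times M)_{\partial V}$, and Lemma \ref{patch} concludes.
\end{proof}

Our flexible points will come from the following lemma. A \emph{spray} on an open set $U\subset X$ means a holomorphic map $\Psi:U\times\bC\to X$ with $\Psi(y,0)=y$.

\begin{lemma}\label{spray}
Let $\Psi_1,\dots,\Psi_r$ be sprays defined near $y_*$, and suppose that the vectors $\partial_t\Psi_i(y_*,0)$ span $T_{y_*}X$. Then all the points $\Psi_i(y_*,t)$, $t\in\bC$, are flexible.
\end{lemma}

\begin{proof}
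Assume that the first $n$ vectors form a basis. Put $Y_0=y$ and $Y_i=\Psi_i(Y_{i-1},t_i)$, as maps of $(y,t_1,\dots,t_n)$ near $(y_*,0)$. Each is a thickening in $y$, and $Y_{i-1}\sim Y_i$ by Remark \ref{runge}. So $Y_0\sim Y_n$. Since $(Y_0,Y_n)$ is a local biholomorphism to $X\times X$, the point $y_*$ is flexible.

Now fix $i$ and $t$. For $y,y'$ near $y_*$ we have $\Psi_i(y,t)\sim y\sim y'\sim\Psi_i(y',t)$. By Lemma \ref{trans}, $\Psi_i(y_*,t)$ is flexible if $\Psi_i(\cdot,t)$ is a local biholomorphism at $y_*$. This excludes only a discrete set of values of $t$, and Proposition \ref{disc} takes care of those.
\end{proof}

\section{Holomorphic Cylinders along Elliptic Curves}\label{cyl}

In this section $X$ is a smooth quasi-projective fourfold.

\subsection{Non-resonant elliptic curves}

\begin{definition}
A smooth elliptic curve $E\subset X$ is \emph{non-resonant} if its normal bundle is a sum $N=L_1\oplus L_2\oplus L_3$ of pairwise non-isomorphic line bundles of degree zero, and no product of two or three of the $L_i$ (repetitions allowed) is isomorphic to one of them.
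\end{definition}

In particular the bundles $L_i$ and $L_i\otimes L_j$ are non-trivial. Write $E=\bC/\Gamma$, with covering map $e:\bC\to E$. The unitary flat structures of the $L_i$ identify $N$ with $(\bC\times\bC^3)/\Gamma$. Here $\Gamma$ acts on the coordinates $(h,w)$ by translations in $h$ and diagonal unitary maps in $w$.

Let $I$ be the ideal sheaf of $E$. Let $\cT^k$ be the sheaf of vector fields $v$ with $v(\cO)\subset I^k$ and $v(I)\subset I^{k+1}$. In coordinates $(h,w)$ these are the fields with components $(O(|w|^k),O(|w|^{k+1}))$, and we say that such an expression has \emph{weight} at least $k$. The quotient $\cT^k/\cT^{k+1}$ is an extension built from $S^kN^*\otimes T_E$ and $S^{k+1}N^*\otimes N$. So it has no cohomology for $k=1,2$. This has two consequences, as in V.~I.~Arnold's work \cite{Arn76}.

First, the flat vector field $\partial_h$ on $N$ defines a section of $\cT^0/\cT^1$, which lifts uniquely to
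$$\xi\in H^0(E,\cT^0/\cT^3).$$
In particular $\xi$ has a well-defined $2$-jet at each point of $E$.

Second, we can cover the zero section of $N$ by finitely many open sets with holomorphic embeddings $\varphi_a$ into $X$, inducing the identity on $E$ and on $N$, such that
\begin{equation}\label{charts}
\varphi_b^{-1}\varphi_a(h,w)=(h,w)+(O(|w|^3),O(|w|^4)).
\end{equation}
Indeed, the terms of weight $1$ of the transition maps form a cocycle, which can be removed, and then so do the terms of weight $2$. By uniqueness, $\partial_h$ represents $\xi$ in these charts.

When $K_X$ is trivial we have $L_1\otimes L_2\otimes L_3\simeq\cO_E$. This creates obstructions in weight $3$, so Arnold's linearization theorem does not apply. We use the following substitute.

\begin{proposition}\label{tube}
There are $c>0$ and a holomorphic map
$$\sigma:\{(h,w)\in\bC\times\bC^3:\ |w|^3(1+|h|)<c\}\to X$$
with $\sigma(h,0)=e(h)$, which is a local biholomorphism at $(0,0)$, and such that $\sigma_*\partial_h$ represents $\xi$ near $e(0)$.
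\end{proposition}

\begin{proof}
\emph{Step 1: a $\bar\partial$-equation.} Choose holomorphic charts $\kappa_x$ of $X$, centred at $x\in E$ and depending smoothly on $x$. For instance, project orthogonally to $T_xX$ in the affine chart of projective space centred at $x$. Let $(\rho_a)$ be a partition of unity on $E$ subordinate to the cover above. For $V=(V_0,W)\in\bC\times\bC^3$ small, put
$$\Phi(h,V)=\kappa_{e(h)}^{-1}\Big(\sum_a\rho_a(e(h))\,\kappa_{e(h)}\big(\varphi_a(h+V_0,W)\big)\Big).$$
This map is smooth in $h$, holomorphic in $V$ and $\Gamma$-invariant. By (\ref{charts}), $\varphi_a^{-1}\Phi$ equals $(h+V_0,W)$ up to terms of weight at least $3$ in $W$. A map $h\mapsto\Phi(h,V(h))$ is holomorphic exactly when
\begin{equation}\label{dbar}
\db V=B(h,V),\qquad B=-(\partial_V\Phi)^{-1}\db\Phi .
\end{equation}
Here $B$ has weight at least $3$ and is holomorphic in $V$ on a fixed polydisc. It is bounded, by equivariance.

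Each coefficient of the part of weight $3$ of $B$ is a smooth section of a flat line bundle on $E$, depending holomorphically on $V_0$. So this part equals $v(V)+\db b(h,V)$, where $v$ and $b$ are equivariant of weight $3$ and $v$ does not depend on $h$. After replacing $\Phi(h,V)$ by $\Phi(h,V+b(h,V))$, we may assume that $B-v$ has weight at least $4$.

\emph{Step 2: function spaces.} Put $\langle h\rangle=\max(1,|h|)$, and let $\rho>0$ be small. For $s\ge0$ let $\cA_s$ be the Banach space of series $u=\sum_{|\alpha|\ge s}u_\alpha(h)w^\alpha$ with continuous coefficients and
$$\|u\|_s=\sum_\alpha\rho^{|\alpha|}\sup_h|u_\alpha(h)|\,\langle h\rangle^{-(|\alpha|-s)/3}<\infty .$$
We have $\|uu'\|_{s+s'}\le\|u\|_s\|u'\|_{s'}$, and $\|u\|_{s'}\le\|u\|_s$ for $s'\le s$. Moreover $|u|\le\|u\|_s$ wherever $\max|w_j|\le\rho\langle h\rangle^{-1/3}$.

For $s=1/2$ and $s=3/2$, the operator $\db$ has a right inverse $T:\cA_{s+3}\to\cA_s$ with norm bounded independently of $\rho$. To see this, take a coefficient $f$ with $|f|\le\langle h\rangle^{a-1}$, where $a=(|\alpha|-s)/3$. Put $k=\lceil a\rceil$ and
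$$Tf(h)=\frac1\pi\int_{|\zeta|\le1}\frac{f(\zeta)}{h-\zeta}\,dA+\frac1\pi\int_{|\zeta|>1}\Big(\frac h\zeta\Big)^k\frac{f(\zeta)}{h-\zeta}\,dA .$$
The first term is bounded. By scaling, the second is at most
$$|h|^a\int_{\bC}|\zeta|^{-1-(k-a)}|1-\zeta|^{-1}\,dA .$$
This integral converges and takes only three values, since $k-a\in\{1/6,1/2,5/6\}$.

\emph{Step 3: the fixed point.} Let $V^0(h,w)$ be the flow of $v$ at time $\bar h$, starting from $(0,w)$. Then $\db V^0=v(V^0)$. By homogeneity, the coefficient of $\bar h^j$ in $V^0$ has degree $3j$ in $w$ in the first component, and degree $3j+1$ in the others. These coefficients grow at most exponentially in $j$. So the first component of $V^0$ has norm $O(\rho^3)$ in $\cA_0$, and the others have norm $O(\rho)$ in $\cA_1$.

For $U\in\cA_{1/2}\times\cA_{3/2}^3$ of norm at most $\rho^2$, put $R(U)=B(h,V^0+U)-v(V^0)$. Expand $B$ as a power series in $V$ and use Cauchy's estimates. Since $B-v$ has weight at least $4$, the element $R(0)$ has norm $O(\rho^4)$ in $\cA_4\times\cA_5^3$. Since $B$ has weight at least $3$, the map $R$ is Lipschitz with constant $O(\rho^2)$ as a map to $\cA_{7/2}\times\cA_{9/2}^3$. So for small $\rho$ the map $T\circ R$ has a fixed point $U$, and $U$ has weight at least $4$.

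Now $V=V^0+U$ solves (\ref{dbar}) in the sense of distributions. It is locally of class $W^{1,q}$ in $h$ for all finite $q$, so the chain rule applies. Hence $\sigma(h,w)=\Phi(h,V(h,w))$ is holomorphic. Near the origin $\varphi_a^{-1}\sigma$ is the identity up to terms of weight at least $3$, which gives the remaining assertions.
\end{proof}

\subsection{Engel points}

Let $E_1,E_2\subset X$ be non-resonant elliptic curves through a point $p$, with associated fields $\xi_1,\xi_2$. Put $\eta=[\xi_1,\xi_2]$. The vectors $\eta$ and $[\xi_i,\eta]$ at $p$ depend only on the $2$-jets of $\xi_1$ and $\xi_2$, so they are well defined.

\begin{definition}
We call $p$ an \emph{Engel point} if both determinants
$$J_i=\det(\xi_1,\xi_2,\eta,[\xi_i,\eta])(p),\qquad i=1,2,$$
are non-zero.
\end{definition}

\begin{theorem}\label{cross}
If two non-resonant elliptic curves $E_1,E_2\subset X$ meet at an Engel point, then every point of $E_1\cup E_2$ is flexible.
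\end{theorem}

We will rescale at $p$, as in the nilpotent approximation of sub-Riemannian geometry \cite{Bel96}. The limit is a problem about Laurent polynomials, which we state now and solve in Section \ref{explicit}.

For a Laurent series $g=\sum g_kz^k$ put $g_-=\sum_{k<0}g_kz^k$. For $u=\sum_{|k|\le3}u_kz^k$ put
$$\gamma_u=\big(u,\ u_-,\ (u^2)_-,\ (u^3)_-\big),\qquad
\Theta(u)=\big(u_0,\ (u^2)_0,\ (u^3)_0,\ \gamma_u(1)\big).$$
Thus $\Theta$ is a polynomial map $\bC^7\to\bC^3\times\bC^4$. Let $y_0=(0,0,1,0)$.

\begin{lemma}\label{model}
The equation $\Theta(u)=(0,y_0)$ has eight solutions at which $d\Theta$ is invertible and $u_{-3}u_3\ne0$. The corresponding vectors $\gamma_u'(1)$ span $\bC^4$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{cross}]
Let $\sigma_1,\sigma_2$ be given by Proposition \ref{tube}, with $\sigma_i(0,0)=p$. Near $p$ we represent $\xi_i$ by $\sigma_{i*}\partial_h$.

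\emph{Step 1: coordinates.} Since $J_1J_2\ne0$, there is $\lambda\ne0$ such that $K=\lambda\xi_1-\xi_2$ satisfies $[K,\eta]\in\langle\xi_1,\xi_2,\eta\rangle$ at $p$. Put $K_1=[\xi_2,K]=-\lambda\eta$ and $K_2=[\xi_2,K_1]$. Then $\xi_2,K,K_1,K_2$ form a basis at $p$. Use the coordinates
$$(u,P_1,P_2,P_3)\mapsto\exp(u\xi_2)\circ\exp(P_1K)\circ\exp(P_2K_1/2)\circ\exp(P_3K_2/6)\,(p).$$
We have $\xi_2=\partial_u$, and Taylor's formula in $u$ gives
$$K=\partial_{P_1}+u\big(2\partial_{P_2}+O(P)\big)+u^2\big(3\partial_{P_3}+O(P)\big)+O(u^3).$$
The coefficient of $uP_1\partial_{P_3}$ is the $\partial_{P_3}$-component of $[K,K_1](p)$. It vanishes by the choice of $\lambda$.

Let $\delta_\epsilon(u,P)=(\epsilon u,\epsilon P_1,\epsilon^2P_2,\epsilon^3P_3)$. It follows that $\epsilon\,\delta_\epsilon^*(\lambda\xi_1)$ extends holomorphically to $\epsilon=0$, with value
$$\partial_u+\partial_{P_1}+2u\,\partial_{P_2}+3u^2\partial_{P_3}.$$
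Let $G(v,Q)$ be the flow of $\lambda\xi_1$ at time $v$ starting from $(0,Q)$, and put $G_\epsilon=\delta_\epsilon^{-1}G\delta_\epsilon$. On any bounded set, $G_\epsilon$ is holomorphic in $\epsilon$ near $0$, and
$$G_0(v,Q)=(v,\ Q_1+v,\ Q_2+v^2,\ Q_3+v^3).$$

Let $\Sigma_2(u,P)\in X$ be the point with coordinates $(u,P)$, and put $\Sigma_1=\Sigma_2\circ G$. These charts straighten $\xi_2$ and $\lambda\xi_1$ respectively. Hence
$$\Sigma_1(v,Q)=\sigma_1(\lambda v+\alpha_1(Q),\beta_1(Q)),\qquad\Sigma_2(u,P)=\sigma_2(u+\alpha_2(P),\beta_2(P)),$$
for germs $\alpha_i,\beta_i$ vanishing at $0$. These formulas extend $\Sigma_1$ to a domain $|Q|^3(1+|v|)<c'$, and $\Sigma_2$ to a domain $|P|^3(1+|u|)<c'$.

\emph{Step 2: the cylinders.} Let $\cH$ be the space of bounded holomorphic functions on the annulus $1/2<|z|<2$. Let $\cH_{\ge k}$ and $\cH_{\le k}$ be the subspaces defined by the range of exponents in the Laurent series. The Laurent projections are bounded. Consider the equations
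\begin{equation}\label{cylinder}
(u,P)=G_\epsilon(v,Q),\qquad (u,P)(1)=y,
\end{equation}
with unknowns $v\in\cH_{\ge-3}$, $Q\in\cH_{\ge1}^3$, $u\in\cH_{\le3}$ and $P\in\cH_{\le-1}^3$.

For $\epsilon=0$ they say that $u=v$ has exponents between $-3$ and $3$, that $P_j=(u^j)_-$ and $Q_j=P_j-u^j$, and that $\Theta(u)=(0,y)$. The same elimination applies to the linearized equations with an arbitrary right-hand side. It shows that the linearization is invertible when $d\Theta$ is. By the implicit function theorem, each of the eight solutions of Lemma \ref{model} extends to a solution of (\ref{cylinder}) depending holomorphically on $(\epsilon,y)$ near $(0,y_0)$.

Define
$$f_{\epsilon,y}(z)=\begin{cases}\Sigma_1\big(\delta_\epsilon(v(z),Q(z))\big)&\text{if }0<|z|<2,\\ \Sigma_2\big(\delta_\epsilon(u(z),P(z))\big)&\text{if }|z|>1/2.\end{cases}$$
For $0<|z|<2$ we have $|Q|\le C|z|$ and $|v|\le C|z|^{-3}$. So $|Q|^3(1+|v|)$ is bounded, and the first formula makes sense for small $\epsilon$. The second is similar, and the two agree on the annulus. We have obtained holomorphic maps $f_{\epsilon,y}:\bC^*\to X$ with $f_{\epsilon,y}(1)=\Sigma_2(\delta_\epsilon y)$.

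\emph{Step 3: flexibility.} For small $\epsilon\ne0$, the map $y\mapsto\Sigma_2(\delta_\epsilon y)$ is a chart. In this chart the eight maps $(y,t)\mapsto f_{\epsilon,y}(e^t)$ are sprays. Their directions at $y_0$ tend to the vectors $\gamma_u'(1)$ as $\epsilon\to0$, so they span. By Lemma \ref{spray}, the point $f_{\epsilon,y_0}(z)$ is flexible for all small $\epsilon\ne0$ and all $z\in\bC^*$.

Fix one of the eight families, with $y=y_0$, and write $v_\epsilon,Q_\epsilon$ for its components. Every point of $E_1$ equals $\Sigma_1(v_*,0)$ for some $v_*\ne0$. The function $z^3v_\epsilon(z)$ is holomorphic near $(\epsilon,z)=(0,0)$, where its value is $u_{-3}\ne0$. So the equation $\epsilon z^3v_\epsilon(z)=v_*z^3$ has a holomorphic solution $\epsilon(z)=v_*z^3/u_{-3}+\cdots$. The map $z\mapsto f_{\epsilon(z),y_0}(z)$ has the form $\Sigma_1(v_*,O(z))$. It extends to a small disc centred at $\Sigma_1(v_*,0)$, whose points with $z\neq0$ are flexible. By Proposition \ref{disc} the centre is flexible. The same argument at $z=\infty$, using $u_3\ne0$, applies to $E_2$.
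\end{proof}

\subsection{Explicit computation in the model}\label{explicit}

\begin{proof}[Proof of Lemma \ref{model}]
If $g=(1-z)\psi$ for a Laurent polynomial $\psi$, then
$$g_-(1)=\psi_{-1},\qquad g_0=\psi_0-\psi_{-1},\qquad (g_-)'(1)=-\psi_-(1).$$
The three linear equations $u(1)=u_-(1)=u_0=0$ therefore mean that
$$u=(1-z)\phi,\qquad\phi=az^{-3}+bz^{-2}+cz+dz^2 .$$
The other four say that the coefficients of $z^{-1}$ and $z^0$ equal $1$ in $(1-z)\phi^2$ and vanish in $(1-z)^2\phi^3$. They are equivalent to
\begin{align*}
bd-ac&=1,& ac^2-2b^2d+b^2c+2abd&=0,\\
2(ad+bc)&=ac+bd,& b^2d-2ac^2+bc^2+2acd&=0.
\end{align*}
On the open set $abcd\ne0$ put $b=sa$, $c=td$, $q=st$ and $r=s-t$. The system becomes
$$rad=1,\qquad s+t=2+2q,\qquad t^2d=s(q+r)a,\qquad s^2a=t(q-r)d .$$
Eliminating $d$ turns the last equation into $r^2=q^2-q$. Since $r^2=(2+2q)^2-4q$, this reads
$$3q^2+5q+4=0 .$$
The two roots are simple, and at each of them $q$, $r$ and $q+r$ are non-zero. Each root gives two pairs $(s,t)$, and each pair gives two values of $(a,d)$. All these steps are unramified. So there are eight simple solutions, and they satisfy $u_{-3}u_3=-ad\ne0$.

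For such a solution,
$$-\gamma_u'(1)=\big(a+b+c+d,\ \ a+b,\ \ 2(ad+bc),\ \ 3(ac^2-b^2d)\big).$$
After a fixed linear change of coordinates this vector becomes
$$(Z_1,Z_2,Z_3,Z_4)=(a+b+c+d,\ \ a+b-c-d,\ \ ad+bc,\ \ ac^2-b^2d).$$
The solutions are permuted by $(a,b,c,d)\mapsto i(d,c,b,a)$, which multiplies the $Z_j$ by $i,-i,-1,i$ respectively. They are also permuted by complex conjugation. So the span of our eight vectors contains
$$(Z_1,0,0,Z_4),\quad(\bar Z_1,0,0,\bar Z_4),\quad(0,Z_2,0,0),\quad(0,0,Z_3,0).$$
It remains to check, for one solution, that $Z_1Z_2Z_3\ne0$ and that $Z_4/Z_1$ is not real.

We have $Z_3=ad(1+q)\ne0$. Take $q=(-5+i\sqrt{23})/6$ and $r\approx1.2646-0.8428i$. Up to a common factor, $(a,b,c,d)=(t^2,\ qt,\ q(q+r),\ s(q+r))$. To three decimals this is
$$(-1.273-1.137i,\ \ -0.588-1.389i,\ \ -0.325+0.381i,\ \ 0.361+0.128i).$$
Hence $Z_1Z_2\ne0$. Finally $Z_4/Z_1=Z_4/((bd-ac)Z_1)$. The last expression does not depend on the common factor, and its value is approximately $0.042-0.200i$.
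\end{proof}

\section{Sextic Fourfolds}\label{sextic}

We describe the plane cubics on a sextic in \ref{cubics}. In \ref{proofmain} we prove Theorem \ref{main}, assuming that Engel points occur. We verify this in \ref{engel}.

\subsection{Plane cubics}\label{cubics}

Use coordinates $[z_0:z_1:z_2:x_1:x_2:x_3]$ on $\bP^5$, and let $\Pi=\{x=0\}$. A sextic $X$ containing a cubic $E_1=\{c_1=0\}\subset\Pi$ has an equation
\begin{equation}\label{F}
F=c_1c_2+\sum_jx_jA_j+\sum_{i\le j}x_ix_jC_{ij}+O(|x|^3),
\end{equation}
where $c_2$, $A_j$, $C_{ij}$ are forms in $z$ of degrees $3$, $5$, $4$. It also contains $E_2=\{c_2=0\}\subset\Pi$.

Assume that $E_1$ and $E_2$ are smooth and meet in nine distinct points, and that $A=(A_1,A_2,A_3)$ vanishes at none of them. Then $X$ is smooth along $E_1\cup E_2$. The normal bundle of $E_1$ is the kernel of $(c_2,A):\cO(3)\oplus\cO(1)^3\to\cO(6)$, and similarly for $E_2$. Projecting to $\cO(1)^3$ gives
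\begin{equation}\label{normal}
N_{E_i/X}=\Big\{x\in\cO_{E_i}(1)^3:\ \sum_jA_j(q)x_j(q)=0\ \text{ for all }q\in E_1\cap E_2\Big\}.
\end{equation}
The nine points impose independent conditions on forms of degree at least $4$. So the values of the $A_j$ and $C_{ij}$ at these points can be prescribed.

Let $\cI$ be the space of pairs $(X,E_1)$ as above, with $\Pi$ variable, such that $E_1$ and $E_2$ are both non-resonant. It is Zariski open in a projective bundle over the space of smooth plane cubics. Since $N_{E_1/X}$ has no cohomology, the projection from $\cI$ to the space of sextics is \'etale. Let $\tilde\cI\to\cI$ be the \'etale cover of degree nine obtained by marking a point $p\in E_1\cap E_2$. It is irreducible, because the triples $(p,c_1,c_2)$ with $c_1(p)=c_2(p)=0$ form a vector bundle over $\Pi$.

The spaces $H^0(\cT^0/\cT^3)\simeq H^0(\cT^0/\cT^1)$ attached to $E_i$ have constant dimension $4$, so they form holomorphic vector bundles on $\cI$. The unitary connection on a line bundle of degree zero depends real analytically on the curve and the bundle. Hence, in local trivializations, $J_1$ and $J_2$ are real analytic functions on $\tilde\cI$.

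\begin{proposition}\label{generic}
The space $\tilde\cI$ is not empty, and neither $J_1$ nor $J_2$ vanishes identically on it.
\end{proposition}

\subsection{Proof of the main theorem}\label{proofmain}

Since $\tilde\cI$ is a connected manifold, Proposition \ref{generic} shows that $\{J_1J_2=0\}$ is closed of measure zero. The image of its complement in the space of sextics is open and has full measure. Let $X$ be a smooth sextic in this image.

Let $Z\subset X$ be the closed set of non-flexible points. By Theorem \ref{cross}, $Z$ does not meet $X\cap\Pi=E_1\cup E_2$. Suppose that $Z$ contains a point, and let $M\simeq\bP^3$ be spanned by this point and $\Pi$. Then $Z\cap M$ is a non-empty compact subset of $M\setminus\Pi\simeq\bC^3$. Place the origin of $\bC^3$ outside $Z$, and let $x_*$ be a point of $Z\cap M$ of maximal norm.

Consider the complex affine plane tangent at $x_*$ to the sphere of radius $|x_*|$. It meets the closed ball only at $x_*$, and it meets the hypersurface $X$ in a set of positive dimension at $x_*$. Parametrize a branch of a curve in this set. We get a holomorphic disc in $X$, centred at $x_*$, whose boundary avoids $Z$. This contradicts Proposition \ref{disc}. So $Z$ is empty, and $X$ is an Oka manifold by Theorem \ref{oka}.

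The other assertions hold for every connected Oka manifold. The surjective map is provided by \cite{For17b}. Interpolation on a discrete subset of $\bC$ gives a dense entire curve. Jet interpolation gives, for each $x\in X$, a map $\bC^4\to X$ sending $0$ to $x$ with invertible differential there \cite{For17}. Composing it with dilations shows that the pseudovolume form and the pseudometric vanish at $x$. \qed

\subsection{Existence of Engel points}\label{engel}

We will use the following form of Manin's theorem of the kernel.

\begin{thm}\emph{(\cite{Man63})}
Consider a non-isotrivial algebraic family of elliptic curves over a curve, with an algebraic family of line bundles of degree zero. If the unitary monodromy characters of these bundles are constant over some non-empty open subset of the base, then the bundles are torsion.
\end{thm}

\begin{proof}[Proof of Proposition \ref{generic}]
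Exchanging $E_1$ and $E_2$ exchanges the zero sets of $J_1$ and $J_2$. So it is enough to find one point of $\tilde\cI$ with $J_2\ne0$.

\emph{Step 1: the normal bundles.} Take a smooth cubic $E_1$, two very general triples of points $T_1,T_2\subset E_1$, and a general pencil of cubics through $T_1\cup T_2$ containing $E_1$. We take $E_1$ general as well, so that the pencil is non-isotrivial. Let $T_3$ be the remaining triple of base points, and fix $p\in T_1$. Choose $A$ so that the linear form $\sum A_j(q)x_j$ is a non-zero multiple of
$$x_1\ \ (q\in T_1),\qquad x_2-a_qx_1\ \ (q\in T_2),\qquad x_3\ \ (q\in T_3).$$
The constants $a_q$ are chosen below.

For $E$ in the pencil close to $E_1$, put $L_j=\cO_E(1)(-T_j)$. The product of the three bundles is trivial. On $E_1$, the pair $(L_1,L_2)$ is very general, so a relation $\bigotimes L_j^{m_j}\simeq\cO$ forces $m_1=m_2=m_3$. A resonance would have $\sum m_j\in\{1,2\}$. So the $L_j$ are pairwise non-isomorphic and have no resonance, on $E_1$ and hence on all nearby $E$.

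Since $\cO_E(T_1-T_2)$ is non-trivial, there is a unique rational function $g$ on $E$ with at most simple poles on $T_1$, no other poles, and $g(q)=a_q$ for $q\in T_2$. We choose the $a_q$ so that $g$ has a pole at $p$ when $E=E_1$. By (\ref{normal}), the map $(l_1,l_2,l_3)\mapsto(l_1,\,gl_1+l_2,\,l_3)$ identifies $L_1\oplus L_2\oplus L_3$ with the normal bundle of $E$, for $E=E_1$ and $E=E_2$. So every $E_2\ne E_1$ close to $E_1$ in the pencil gives a point of $\tilde\cI$, whatever the higher terms of (\ref{F}).

Trivialize $\cO(1)$ locally by a linear form in $z$. In the charts (\ref{charts}) of either curve we have
\begin{equation}\label{linear}
x=(s_1w_1,\ \ gs_1w_1+s_2w_2,\ \ s_3w_3)+O(|w|^2).
\end{equation}
Here $s_j(h)$ is a flat frame of $L_j$, viewed as a function with simple zeros on $T_j$.

\emph{Step 2: the first bracket.} We have $\xi_ix_j(p)=0$ for all $i,j$. Applying $\xi_1\xi_2$ and $\xi_2\xi_1$ to the equation $F=0$ gives
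$$\xi_1\xi_2x_1(p)=\xi_2\xi_1x_1(p)=-\frac{\xi_1(c_2)\,\xi_2(c_1)}{A_1}(p)=:\kappa\ne0 .$$
Work in a chart of $E_1$ with $h(p)=0$, and let $\nu\neq0$ be the $w$-component of $\xi_2(p)$. The linear part of (\ref{linear}) vanishes on $\nu$ at $h=0$. So $\nu_3=0$, $\nu_1\ne0$, and the function $g+s_2\nu_2/(s_1\nu_1)$ is regular at $p$. Call its value there $m(E_1)$. Differentiating (\ref{linear}) in $h$ gives $\xi_2\xi_1x_2(p)=\kappa\,m(E_1)$ and $\xi_2\xi_1x_3(p)=0$. The same holds with the two curves exchanged, so
\begin{equation}\label{first}
\eta x_2(p)=\kappa\,\big(m(E_2)-m(E_1)\big),\qquad\eta x_3(p)=0 .
\end{equation}

Let us compute $m(E)$. The form $\omega=d\log(s_1/s_2)$ has residues $1$ on $T_1$ and $-1$ on $T_2$. Its periods are purely imaginary, because the flat structures are unitary. Write $g=r/h+g_0+O(h)$ and $\omega=(1/h+\omega_0+O(h))\,dh$ at $p$. Then
$$m(E)=g_0+r\,\omega_0,$$
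where $g_0$ and $r\ne0$ depend holomorphically on $E$.

Suppose that $m(E)$ were constant near $E_1$. Then $\omega_0$, and hence $\omega$, would depend holomorphically on $E$. The periods of $\omega$, being imaginary, would be constant. By Manin's theorem $L_1\otimes L_2^{-1}$ would be torsion, which it is not. We may therefore fix $E_2$ with $m(E_2)\ne m(E_1)$. By (\ref{first}), the vectors $\xi_1,\xi_2,\eta$ then form a basis of the kernel of $dx_3$ in $T_pX$. This holds for every choice of the $C_{ij}$. It remains to arrange that $[\xi_2,\eta]x_3(p)\ne0$.

\emph{Step 3: the second bracket.} In the charts of $E_1$, the restriction of $x_3$ to $\{w_3=0\}$ vanishes to second order in $w$. By (\ref{charts}), its quadratic part is a global section
$$t\in H^0\big(E_1,\ S^2(L_1\oplus L_2)^*\otimes\cO(1)\big).$$
Near $p$ we have $x_3=U\cdot(w_3+t/s_3)+O(|w|^3)$, with a unit $U=s_3+O(|w|)$. Hence
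\begin{equation}\label{xi3}
\xi_1x_3\equiv U\,\partial_h(t/s_3)\pmod{(x_3)+I_{E_1}^3}.
\end{equation}
In the same way $\xi_2x_3$ lies in $(x_3)+I_{E_2}^2$, and so does $\xi_2^2x_3$. Recall that $\xi_1x_3$ and $\xi_2\xi_1x_3$ vanish at $p$, and that $\xi_2$ is tangent to $E_2$. It follows that $\xi_2\xi_1\xi_2x_3$ and $\xi_1\xi_2^2x_3$ vanish at $p$. Restricting (\ref{xi3}) to $E_2$, we get
\begin{equation}\label{second}
[\xi_2,\eta]x_3(p)=-\xi_2^2\xi_1x_3(p)=-2s_3(p)\,\partial_h\big(t(\nu)/s_3\big)\big|_{h=0}.
\end{equation}

By non-resonance, $S^2(L_1\oplus L_2)^*\otimes L_3$ has no cohomology. So $t$ is determined by its values on $T_3$. At $q\in T_3$ we have $c_2(q)=A_1(q)=A_2(q)=0$. The quadratic part in $w$ of the equation $F=0$, taken on $\{w_3=0\}$ over $q$, therefore reads
$$A_3(q)\,t(q)+\sum_{i\le j}C_{ij}(q)\,x_i^{(1)}x_j^{(1)}+R_q=0 .$$
Here $x^{(1)}$ is the linear part of (\ref{linear}), and $R_q$ involves only the first derivatives of the chart along $E_1$. These derivatives are given by the unique splitting of $TX|_{E_1}\to N_{E_1/X}$, which does not depend on the $C_{ij}$.

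Changing the three values of $C_{11}$ on $T_3$ thus adds to $t$ an arbitrary section $t'$ of $L_1^{-2}\otimes\cO(1)$. This bundle has degree $3$, so we can choose $t'$ with a simple zero at $p$. Since $\nu_1\ne0$, this changes the value of (\ref{second}). Hence $J_2\ne0$ for a suitable $C_{11}$.
\end{proof}

\end{document}
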